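\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sm}{\setminus}
\newcommand{\In}{\subseteq}

\title{On the minimum degree threshold for designs in graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $(r,t)$-design in a graph $G$ is a family of $r$-cliques of $G$ such that each $t$-clique of $G$ lies in exactly one of them. For $t=2$ this is a $K_r$-decomposition of $G$, and for complete $G$ it is a Steiner system. Let $\delta_{r,t}$ be the minimum degree threshold above which the natural divisibility conditions guarantee an $(r,t)$-design. We prove the following:
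\begin{enumerate}[label=(\roman*)]
\item for each fixed $t\ge2$, $\delta_{r,t}\le 1-(1-o(1))/(\eul r)$ as $r\to\infty$;
\item $\delta_{r,t}=1-(1+o(1))/(\eul r)$ as $t\to\infty$, uniformly over $r\ge4^t$;
\item for all $r>t\ge2$, minimum degree $(1-1/(9r+t))n$ guarantees a fractional $(r,t)$-design.
\end{enumerate}
The constant $\eul$ is that of the Lov\'asz local lemma, and our designs are built from Shearer's extremal distribution for that lemma. The optimal constant for $t=2$ is not determined here.
\end{abstract}

\maketitle

\section{Introduction}

Let $r>t\ge2$. Keevash~\cite{Ke} proved that, for large $n$, the obvious divisibility conditions suffice for the existence of a Steiner system, that is, a family of $r$-subsets of an $n$-set covering every $t$-subset exactly once. The case $t=2$ is due to Wilson~\cite{W75}. We ask what remains true when certain pairs of points are forbidden from lying in a common block, so that the blocks have to be cliques of a given graph $G$.

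A \emph{$t$-graph} is a family of $t$-sets. An \emph{$r$-decomposition} of a $t$-graph $H$ is a family of $r$-sets whose $t$-subsets partition $H$. For this to exist, $H$ must be \emph{$r$-divisible}: for $0\le i<t$, the number of edges containing any given $i$-set must be a multiple of $\binom{r-i}{t-i}$. Let $\cK_t(G)$ be the $t$-graph formed by the $t$-cliques of a graph $G$. An \emph{$(r,t)$-design in $G$} is an $r$-decomposition of $\cK_t(G)$, and $t$ is its \emph{strength}. Its blocks are necessarily cliques of $G$. We call $G$ \emph{$(r,t)$-divisible} if $\cK_t(G)$ is $r$-divisible.

Let $\delta_{r,t}$ be the infimum of those $\delta$ for which every sufficiently large $(r,t)$-divisible graph $G$ with $\delta(G)\ge\delta|G|$ has an $(r,t)$-design. Thus $\delta_{r,2}$ is the decomposition threshold $\delta_{K_r}$, which Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} showed to be equal to its fractional relaxation. Delcourt and Postle~\cite{DPNW} recently proved that $\delta_{3,2}=3/4$, as conjectured by Nash-Williams. For larger blocks, Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP} disproved the conjectured value $1-1/(r+1)$. Their construction and a theorem of Montgomery~\cite{M} give
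\[
1-\frac{2\sqrt2-2+o(1)}{r}\le\delta_{r,2}\le1-\frac1{100r}.
\]
In this paper we show that $1-\delta_{r,t}$ has order at least $1/r$ for every strength, with a constant independent of $t$, and we find the correct constant when the strength is large.

\subsection{The threshold for designs of large strength}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $t_0\in\mathbb N$ and $\eta>0$ such that the following hold whenever $2\le t\le\eta r$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $r\ge2t^23^t$, then $\delta_{r,t}\le1-(1/\eul-\eps)/r$.
\item If $t\ge t_0$, then $\delta_{r,t}\ge1-(1/\eul+\eps)/r$.
\end{enumerate}
\end{theorem}

\begin{cor}
As $t\to\infty$, we have $\delta_{r,t}=1-\dfrac{1+o(1)}{\eul r}$ uniformly over all $r\ge4^t$.
\end{cor}

By Tur\'an's theorem, the threshold for containing even a single $r$-clique is $1-1/(r-1)$. So, for large blocks, asking for a design of arbitrarily large strength reduces the permissible number of non-neighbours by a factor of asymptotically exactly $\eul$.

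\subsection{Fractional designs and the clique polynomial}

A \emph{fractional $r$-decomposition} of a $t$-graph $H$ gives non-negative weights to the $r$-sets all of whose $t$-subsets lie in $H$, so that each edge of $H$ receives total weight $1$. When $H=\cK_t(G)$ we speak of a \emph{fractional $(r,t)$-design in $G$}. For $U\In V(G)$ put
\[
Z_U(x):=\sum_{S\In U,\ S\text{ a clique}}(-x)^{|S|},
\]
where the empty set counts as a clique. Let $z(G)$ be the least positive root of $Z_{V(G)}$ (it exists by Lemma~\ref{lem:Z}). Shearer~\cite{Sh} showed that $z(G)$ is the exact probability threshold in the local lemma whose dependency graph is the complement of $G$; see also~\cite{SS}. The same parameter governs designs.

\begin{theorem}\label{thm:criterion}
For all $C\ge1$ and $0<\eps<1$ there are $t_0\in\mathbb N$ and $\eta>0$ with the following property. Let $2\le t\le\eta r$, and let $G$ be an $n$-vertex graph with $\delta(G)\ge(1-C/r)n$.
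\begin{enumerate}[label=\rm(\roman*)]
\item If $z(G)\ge(1+\eps)r/n$, then $G$ has a fractional $(r,t)$-design.
\item If $t\ge t_0$ and $G$ has a fractional $(r,t)$-design, then $z(G[A])>(1-\eps)r/n$ for every non-empty set $A$ of at most $Cn/r$ vertices.
\end{enumerate}
\end{theorem}

The polynomial $Z$ is multiplicative under joins. So if $G$ is a join of graphs with at most $Cn/r$ vertices each, as in the construction of~\cite{DHLP}, then (i) and (ii) match: the critical block size for fractional designs of large strength is asymptotically $z(G)n$.

\subsection{Explicit bounds}

The next bound requires no relation between $n$, $r$ and $t$ beyond $r>t$.

\begin{theorem}\label{thm:explicit}
Let $r>t\ge2$. Every $n$-vertex graph $G$ with $\delta(G)\ge(1-1/(9r+t))n$ has a fractional $(r,t)$-design.
\end{theorem}

For $t=2$, this replaces the $100r$ in~\cite{M} by $9r+2$, and Theorem~\ref{thm:main}(i) replaces it by $(\eul+o(1))r$. We make no claim of optimality in this case.

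\subsection{Earlier work}

Minimum codegree conditions for decompositions of $t$-graphs are obtained in~\cite{GKLO,DLP,HP}. For $t\ge3$ they do not apply to $\cK_t(G)$, in which a pair of non-adjacent vertices lies in no edge at all. Moreover, a $(t-1)$-clique may miss a proportion of order $t/r$ of its possible extensions, whereas those results allow a proportion of at most about $r^{1-t}$. Keevash's general theorem~\cite{KeII} does treat complexes with incomplete lower levels. However, its extendability hypothesis involves sets of far more than $r$ vertices, which need not have a common neighbour at our densities.

Several of our ingredients are known. The random clique in Section~\ref{sec:random} is Shearer's~\cite{Sh}. Its continuous analogue, together with the constant $1/\eul$, appears in the theory of point processes with prescribed correlations~\cite{AS,KLS}. The signed weights in Section~\ref{sec:frac} go back to~\cite{GJ,W73} and are used for fractional decompositions in~\cite{BKLMO}, while the idea of correcting small errors inside larger cliques is in~\cite{M,DLP}. We use the refined absorption framework of Delcourt and Postle~\cite{DP}, including their fake edges. The boosters and hinges in Section~\ref{sec:abs} follow Delcourt, Kelly and Postle~\cite{DKP} and Keevash~\cite{KeS}, and we embed them by means of compressions, as in~\cite{GKLMO}.

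\section{Overview of the proofs and organisation of the paper}

For $x<z(G)$, Shearer's distribution produces a random clique $S$ which contains each given clique $T$ with probability exactly $x^{|T|}$. Thus $S$ covers all $t$-cliques equally often, for every $t$ at once. Its only defect is that its size is random. When $xn$ is slightly larger than $r$, the probability that $S$ is too small is exponentially small in $r$. This is small enough to be corrected inside cliques of size $r+t$, which yields a fractional design (Sections~\ref{sec:random} and~\ref{sec:frac}).

To obtain a genuine design we need a sparse absorber for all divisible subgraphs of a sparse reserve $X\In\cK_t(G)$. In the complete $t$-graph this is supplied by~\cite{DP}. The usual way to move such an absorber into another host is to replace each edge by a `fake edge' with the same degrees modulo the relevant integers. This is impossible here, as every $t$-graph in $\cK_t(G)$ has degree zero at each non-adjacent pair. Instead we construct a \emph{retraction}. This is a linear map which sends every small set to a signed sum of cliques, fixes the cliques, and commutes with taking degrees. It therefore preserves divisibility, and carries the whole absorber into $\cK_t(G)$.

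There is little room for embedding gadgets, since $3r$ vertices may have no common neighbour. We build all of them so that only common neighbourhoods of $2r$ vertices are needed. Section~\ref{sec:ext} contains the embedding lemma, Section~\ref{sec:ret} the retraction and Section~\ref{sec:abs} the absorbers. Theorem~\ref{thm:main}(i) is proved in Section~\ref{sec:upper}.

The lower bounds are in Section~\ref{sec:lower}. A design of large strength fixes many moments of the number of points that a random block has in a small set $A$. Inclusion--exclusion then forces $Z_A$ to be positive. When $G[A]$ is random, $Z_A$ is close to the solution of a delay differential equation, and this solution changes sign once the delay exceeds $1/\eul$.

\section{Notation and tools}

Throughout, $G$ is a graph on $n$ vertices and $D:=n-\delta(G)$. So each vertex has at most $D$ non-neighbours, counting itself. The common neighbourhood $N(S)$ of a set $S$ has size at least $n-|S|D$. For a $t$-graph $H$, let $\Delta(H)$ be the largest number of edges containing a $(t-1)$-set. Then each $j$-set with $j<t$ lies in at most $\Delta(H)n^{t-1-j}$ edges. We write $\partial Q$ for the family of $t$-subsets of a set $Q$. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $r$ and $t$.

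We use two theorems from~\cite{DP}.

\begin{theorem}[Refined omni-absorbers \cite{DP}]\label{thm:omni}
For all $r>t\ge1$ there is $C$ such that the following holds. Let $X$ be a $t$-graph on an $n$-set $V$ with $\Delta(X)\le n/C$. Then there are a $t$-graph $A_0$ on $V$, disjoint from $X$, and a family $\cF$ of $r$-sets $Q$ with $\partial Q\In X\cup A_0$, such that
\begin{itemize}
\item $\Delta(A_0)\le C\max\{\Delta(X),n^{1-1/t}\log n\}$;
\item each edge of $X\cup A_0$ lies in at most $C$ members of $\cF$;
\item for each $r$-divisible $L\In X$, some subfamily of $\cF$ is an $r$-decomposition of $L\cup A_0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Nibble with reserves \cite{DP}]\label{thm:nibble}
For all $k\ge2$ and $\beta>0$ there is $\alpha>0$ such that the following holds for all sufficiently large $d$. Let $E$ and $X$ be disjoint sets. Let $\cH_1$ be a $k$-graph on $E$, and let $\cH_2$ be a $k$-graph on $E\cup X$ each of whose edges has exactly one vertex in $E$. Suppose that
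\begin{itemize}
\item all degrees in $\cH_1$ lie between $(1-d^{-\beta})d$ and $d$;
\item in $\cH_2$, the vertices of $E$ have degree at least $d^{1-\alpha}$ and those of $X$ have degree at most $d$;
\item any two vertices lie in at most $d^{1-\beta}$ edges of $\cH_1\cup\cH_2$.
\end{itemize}
Then $\cH_1\cup\cH_2$ has a matching which covers $E$.
\end{theorem}

Besides the Chernoff and bounded differences inequalities, we need the following estimate. It follows from $\ex(\eul^{\sum I_a})\le\eul^{(\eul-1)\mu}$ and Markov's inequality.

\begin{prop}\label{prop:dom}
Suppose that indicators $I_1,\dots,I_m$ are revealed in turn, and that the probability of $I_a=1$ given the past is always at most a constant $p_a$. If $\sum p_a\le\mu$, then $\pr(\sum I_a\ge3\mu)\le\eul^{-\mu}$.
\end{prop}

\section{Random cliques}\label{sec:random}

We first recall the basic properties of $Z$ from~\cite{Sh,SS}, with proofs. For $v\in U$ we have
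\begin{equation}\label{eq:rec}
Z_U(x)=Z_{U-v}(x)-xZ_{U\cap N(v)}(x).
\end{equation}

\begin{lemma}\label{lem:Z}
The root $z(G)$ exists and $z(G)>1/(\eul D)$. If $0\le x<z(G)$, then $0<Z_U(x)\le(1-x)^{|U|}$ for all $U\In V(G)$.
\end{lemma}

\begin{proof}
Let $z_0$ be the least positive number which is a root of some $Z_U$. It exists, as $Z_{\{v\}}(1)=0$. For $0\le x<z_0$ all $Z_U(x)$ are positive, so by~\eqref{eq:rec} they do not increase as $U$ grows. In particular $Z_{U\cap N(v)}(x)\ge Z_{U-v}(x)$, and so $Z_U(x)\le(1-x)Z_{U-v}(x)$. By continuity, $0\le Z_{V(G)}(z_0)\le Z_U(z_0)$ for all $U$. Hence $z(G)=z_0$, which proves the last assertion.

Now let $0\le x\le1/(\eul D)$. We show by induction on $|U|$ that $Z_U(x)>(1-1/D)Z_{U-v}(x)\ge0$ for all $v\in U$. The set $U\cap N(v)$ arises from $U-v$ by deleting at most $D-1$ vertices. Since $(1-1/D)^{D-1}>1/\eul$, induction gives $Z_{U\cap N(v)}(x)<\eul Z_{U-v}(x)$, and the claim follows from~\eqref{eq:rec}.
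\end{proof}

\begin{lemma}\label{lem:random}
Let $0<x<z(G)$. There is a random clique $S$ of $G$ such that $\pr(T\In S)=x^{|T|}$ for every clique $T$. Moreover, if $x(n-tD)=\lambda r$ with $\lambda>1$, then every $t$-clique $T$ satisfies
\[
\pr(|S|<r+t\mid T\In S)\le(\lambda\eul^{1-\lambda})^r.
\]
\end{lemma}

\begin{proof}
Give each clique $S$ the mass $x^{|S|}Z_{N(S)}(x)$, which is positive. For a clique $T$, the total mass of the cliques containing $T$ is
\[
\sum_{S'\supseteq T,\ S'\text{ a clique}}x^{|S'|}\sum_{T\In S\In S'}(-1)^{|S'\sm S|}=x^{|T|}.
\]
Taking $T=\emptyset$ shows that we have defined a probability distribution.

Let $T$ be a $t$-clique and $\theta:=1-1/\lambda$. Since $(1-\theta)^{|S\sm T|}=\sum_{J\In S\sm T}(-\theta)^{|J|}$, Lemma~\ref{lem:Z} gives
\[
\ex\big(\lambda^{-|S\sm T|}\mid T\In S\big)=Z_{N(T)}(\theta x)\le\eul^{-\theta x(n-tD)}=\eul^{(1-\lambda)r}.
\]
Markov's inequality completes the proof.
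\end{proof}

\section{Fractional designs}\label{sec:frac}

In this section put $\kappa:=2^t\binom rt$. The next lemma says that any nearly constant demand on the $t$-subsets of an $(r+t)$-set can be met exactly.

\begin{lemma}\label{lem:decode}
Let $|B|=r+t$, and let $\phi$ be a function on the $t$-subsets of $B$ with $|\phi-1|\le1/\kappa$. Then the $r$-subsets $K$ of $B$ can be given weights $\omega(K)\in[0,2]$ such that $\sum_{K\supseteq T}\omega(K)=\phi(T)$ for every $t$-set $T\In B$.
\end{lemma}

\begin{proof}
For $0\le j\le t$ let
\[
a_j:=(-1)^j\binom{r-t+j-1}{j}\binom tj^{-1}\binom rt^{-1}.
\]
If $T,T'\In B$ are $t$-sets with $|T\sm T'|=i$, then counting the possible sets $B\sm K$ gives
\begin{equation}\label{eq:gadget}
\sum_{K\supseteq T'}a_{|T\sm K|}=\sum_{j=0}^i\binom ij\binom{r-i}{t-j}a_j.
\end{equation}
For $i=0$ this equals $1$. For $i\ge1$, the quantity $\binom{r-i}{t-j}|a_j|$ equals $\prod_{h=1}^{i-1}(r-t+j-h)$ times a factor independent of $j$. This is a polynomial in $j$ of degree $i-1$, so its $i$th difference vanishes and \eqref{eq:gadget} equals $0$.

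Each $t$-subset of $B$ lies in $\binom rt$ of the sets $K$. Hence
\[
\omega(K):=\binom rt^{-1}+\sum_T(\phi(T)-1)a_{|T\sm K|}
\]
has the required sums. Finally,
\[
\sum_T|a_{|T\sm K|}|=\sum_{j=0}^t\binom tj\binom r{t-j}|a_j|\le\binom rt^{-1}\sum_{j=0}^t\binom r{t-j}\binom{r-t+j}j=2^t,
\]
and so $0\le\omega(K)\le2/\binom rt$.
\end{proof}

For later use we allow a sparse family $Y$ of $t$-cliques to be deleted.

\begin{lemma}\label{lem:frac}
Suppose that $0<x<z(G)$ and $x(n-tD)=\lambda r$ with $\lambda>1$. Let $Y\In\cK_t(G)$ satisfy
\begin{equation}\label{eq:small}
(\lambda\eul^{1-\lambda})^r+2^t\Delta(Y)x^rn^{r-1}\le\frac1{\kappa+1}.
\end{equation}
Then $\cK_t(G)\sm Y$ has a fractional $r$-decomposition with all weights at most $2x^rn^t$.
\end{lemma}

\begin{proof}
Let $S$ be as in Lemma~\ref{lem:random}. For each $(r+t)$-clique $B$ put
\[
\pi(B):=x^{-t}\sum_{S_0\supseteq B}\pr(S=S_0)\binom{|S_0|-t}{r}^{-1}\le x^r.
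\]
For each $t$-clique $T$ we then have $\sum_{B\supseteq T}\pi(B)=\pr(|S|\ge r+t\mid T\In S)$.

Call $B$ \emph{good} if it contains no edge of $Y$. For $T\in\cK_t(G)\sm Y$, let $g(T)$ be the sum of $\pi(B)$ over the good $B\supseteq T$. At most $2^t\Delta(Y)n^{r-1}$ sets $B\supseteq T$ are not good: choose the intersection of an edge of $Y$ with $T$, then that edge, and then the rest of $B$. By Lemma~\ref{lem:random} and~\eqref{eq:small} we get $\kappa/(\kappa+1)\le g(T)\le1$.

So Lemma~\ref{lem:decode} applies to each good $B$ with $\phi=1/g$, giving weights $\omega_B$. The sum of $\pi(B)\omega_B$ over all good $B$ gives each $T\in\cK_t(G)\sm Y$ total weight $g(T)/g(T)=1$. The bound on the weights holds as each $r$-set lies in at most $n^t$ sets $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Let $\lambda:=9/\eul$ and $x:=\lambda r/(n-tD)$. Since $n-tD\ge9rD$, we have $x\le1/(\eul D)<z(G)$. Also $\lambda\eul^{1-\lambda}=9\eul^{-9/\eul}<1/3$ and $\kappa+1\le3^r$. So Lemma~\ref{lem:frac} applies with $Y=\emptyset$.
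\end{proof}

The case $Y=\emptyset$ of the following corollary is Theorem~\ref{thm:criterion}(i).

\begin{cor}\label{cor:frac}
For all $C\ge1$ and $0<\eps<1$ there is $\eta>0$ such that, whenever $2\le t\le\eta r$, the following holds for some $c=c(r,t)>0$. If $D\le Cn/r$ and $z(G)\ge(1+\eps)r/n$, then for every $Y\In\cK_t(G)$ with $\Delta(Y)\le cn$, the $t$-graph $\cK_t(G)\sm Y$ has a fractional $r$-decomposition with all weights at most $n^{t-r}/c$.
\end{cor}

\begin{proof}
Let $\lambda:=1+\eps/2$ and $x:=\lambda r/(n-tD)$. As $tD\le C\eta n$, for small $\eta$ we have $0<x<(1+\eps)r/n$. So $x<z(G)$ and $x\le2r/n$. Moreover, $\lambda\eul^{1-\lambda}<1$ depends only on $\eps$, while $\kappa\le(2\eul/\eta)^{\eta r}$ and $r\ge1/\eta$. Hence the first term in~\eqref{eq:small} is at most $1/(2\kappa+2)$ if $\eta$ is small. The same holds for the second term if $c$ is small. Now apply Lemma~\ref{lem:frac}.
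\end{proof}

\section{Extensions and compressions}\label{sec:ext}

In Sections~\ref{sec:ext}--\ref{sec:upper} we fix $t\ge2$ and $r\ge2t^23^t$.

A \emph{complex} $\cC$ is a finite non-empty family of finite sets, called \emph{faces}, which is closed under taking subsets. Its vertex set $V(\cC)$ is the union of its faces. A complex $\cD$ is an \emph{extension} of $\cC$ if $\cC=\{F\in\cD:F\In V(\cC)\}$. The remaining vertices and faces of $\cD$ are \emph{new}.

We call the extension \emph{compressible} if there are a graph $P$ with $V(\cC)\In V(P)$ and a map $\psi\colon V(\cD)\to V(P)$ such that
\begin{enumerate}[label=(C\arabic*)]
\item $\psi$ fixes $V(\cC)$, sends new vertices to $V(P)\sm V(\cC)$, and sends new faces of size $2$ to edges of $P$;
\item $V(P)\sm V(\cC)$ can be ordered so that each vertex has at most $2r$ neighbours among $V(\cC)$ and its predecessors.
\end{enumerate}
If $\cD$ is a compressible extension of $\cC$, witnessed by $(P,\psi)$, and $\cE$ is a compressible extension of $\cD$, witnessed by $(P',\psi')$, then $\cE$ is a compressible extension of $\cC$. To see this, append $P'-V(\cD)$ to $P$, replacing each neighbour $v\in V(\cD)$ of an appended vertex by $\psi(v)$.

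A \emph{complex in $G$} is one whose faces are cliques of $G$. An \emph{embedding} of an extension $\cD$ of such a complex $\cC$ is an injection $V(\cD)\to V(G)$ which fixes $V(\cC)$ and sends faces to cliques. An indexed family of complexes in $G$ is \emph{$(M,k)$-spread} if, for each $0\le j\le k$, each $j$-set is a face of at most $Mn^{-j}$ of its members.

\begin{lemma}\label{lem:embed}
For every $b$ there is $C$ such that the following holds for large $n$. Suppose that $D\le3n/(8r)$, $k\le t-1$ and $M\ge n^k\log^2n$. Let $(\cC_a)$ be an $(M,k)$-spread family of complexes in $G$, and for each $a$ let $\cD_a$ be a compressible extension of $\cC_a$ with at most $b$ vertices.
\begin{enumerate}[label=\rm(\roman*)]
\item The $\cD_a$ have embeddings whose images form a $(CM,k)$-spread family.
\item Suppose also that $k=t-1$, that $M\le n^t/\log n$, and that $Y$ is a $t$-graph with $\Delta(Y)\le n/\log n$. Then in {\rm(i)} we can ensure that the new faces of size $t$ of all the $\cD_a$ have distinct images, none of which lies in $Y$.
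\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a$ and let $(P,\psi)$ witness compressibility. We may assume that $\psi$ is surjective, so $|P|\le b$. Any $2r$ vertices of $G$ have at least $n/4$ common neighbours. So, by (C2), a uniformly random map from $V(P)\sm V(\cC_a)$ to $V(G)$ preserves all edges at these vertices with probability at least $4^{-b}$. By Jensen's inequality, replacing one of these vertices by $m$ non-adjacent twins changes such a probability $p$ to at least $p^m$. Doing this for each vertex in turn, we see that a random map of the new vertices of $\cD_a$ sends all faces to cliques with probability at least $3c$, where $c>0$ depends only on $b$. It therefore gives an embedding with probability at least $2c$.

Put $\mu_j:=(2b)^tMn^{-j}/c$. We embed the $\cD_a$ one after another, and stop if some $j$-set with $j\le k$ has become a face of at least $3\mu_j$ images. Each embedding is chosen uniformly at random; in case (ii) we choose only among those for which no new face of size $t$ is mapped into $Y$ or onto a face of an earlier image. Until we stop, these forbidden sets form a $t$-graph $Y'$ with $\Delta(Y')\le n/\log n+3b\mu_{t-1}=o(n)$. Since each new face contains a new vertex, they exclude only a proportion $o(1)$ of all maps. Thus in both cases we choose uniformly from at least a proportion $c$ of all maps.

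Let $J$ be a $j$-set with $j\le k$. If $J$ is a face of the image of $\cD_a$, then $J_0:=J\cap V(\cC_a)$ is a face of $\cC_a$ and the vertices of $J\sm J_0$ are images of new vertices. Given the past, the latter has probability at most $b^tn^{-|J\sm J_0|}/c$. Each $J_0\In J$ is a face of at most $Mn^{-|J_0|}$ of the $\cC_a$, so these bounds sum to at most $\mu_j$. As $\mu_j\ge\log^2n$, Proposition~\ref{prop:dom} and a union bound over $J$ show that with high probability we never stop.
\end{proof}

\section{Retractions and divisibility}\label{sec:ret}

\subsection{Vectors}

A \emph{$j$-vector} is a formal integer combination $v$ of $j$-sets. Its \emph{terms} are the sets with non-zero coefficient, and it is \emph{on} a complex if all its terms are faces. Let $\|v\|$ be the sum of the absolute values of its coefficients. We identify a $t$-graph with the sum of its edges. For $i\le j$, the $i$-vector $\partial_iv$ is given by $\partial_iv(I):=\sum_{J\supseteq I}v(J)$. For a $k$-vector $w$ and $i\le j\le k$ we have
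\begin{equation}\label{eq:shadow}
\partial_i\partial_jw=\tbinom{k-i}{j-i}\partial_iw.
\end{equation}
A $j$-vector $v$ is \emph{$k$-divisible} if $\binom{k-i}{j-i}$ divides $\partial_iv$ for all $i\le j$, and \emph{null} if $\partial_iv=0$ for all $i<j$. By~\eqref{eq:shadow}, $\partial_jw$ is $k$-divisible for every $k$-vector $w$.

Given distinct $x_1,y_1,\dots,x_i,y_i$, the associated \emph{$i$-octahedron} is the sum of the $2^i$ sets containing one vertex of each pair $\{x_h,y_h\}$, where a set with $m$ of the $y_h$ has sign $(-1)^m$. Octahedra are null. The following is classical~\cite{GJ}.

\begin{lemma}\label{lem:oct}
Every null $i$-vector $u$ with terms in a finite set $W$ is an integer combination of $i$-octahedra with vertices in $W$.
\end{lemma}

\begin{proof}
We use induction on $|W|$; the case $i=0$ is trivial. If $|W|<2i$, then for each $i$-set $I\In W$ we have $u(I)=\sum_{J\In W\sm I}(-1)^{|J|}\partial_{|J|}u(J)=0$. Otherwise pick $x\in W$. The $(i-1)$-vector $J\mapsto u(J\cup\{x\})$ on $W-x$ is null, and so is a combination of $(i-1)$-octahedra. Extend each of these by a pair $x,y$, with $y\in W-x$ not among its vertices. Subtracting the resulting combination from $u$ leaves a null vector with terms in $W-x$.
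\end{proof}

If $u$ is an $i$-vector and $R$ is a set disjoint from its terms, let $u*R$ be obtained by adding $R$ to each term. If $u$ is null, then
\begin{equation}\label{eq:join}
\partial_i(u*R)=u\quad\text{and}\quad\partial_h(u*R)=0\ \text{ for }h<i,
\end{equation}
since the coefficient of a set $J$ on the left is $\partial_{|J\sm R|}u(J\sm R)$.

This gives the following \emph{filling procedure}. Let $j<k$, and let $v_0=v$ be a $k$-divisible $j$-vector on a complex. For $i=0,\dots,j$, suppose that $v_i$ is $k$-divisible and $\partial_hv_i=0$ for all $h<i$. Then
\[
u_i:=\partial_iv_i\big/\tbinom{k-i}{j-i}
\]
is a null $i$-vector on the complex. Write $u_i$ as a sum of null vectors $u$ on the complex, or on an extension of it. For each $u$ take a set $R_u$ of $k-i$ new vertices, and extend the complex by the terms of $u*R_u$ and their subsets. Put $w_i:=\sum_uu*R_u$ and $v_{i+1}:=v_i-\partial_jw_i$. By~\eqref{eq:shadow} and~\eqref{eq:join}, $v_{i+1}$ is $k$-divisible and $\partial_hv_{i+1}=0$ for all $h\le i$. In particular $v_{j+1}=0$, that is,
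\[
v=\partial_j(w_0+\dots+w_j).
\]
Taking $j=k-1$ and never splitting $u_i$, we obtain the following.

\begin{lemma}\label{lem:cone}
Let $2\le k\le t$ and let $v$ be a $k$-divisible $(k-1)$-vector on a complex $\cB$. Then $\cB$ has an extension, with at most $t^2$ new vertices and with new faces of size at most $k$, on which there is a $k$-vector $w$ with $\partial_{k-1}w=v$ and $\|w\|=O(\|v\|)$.\qed
\end{lemma}

\subsection{The retraction}\label{sub:ret}

Let $\cC$ be a complex. For each $\sigma\In V(\cC)$ with $|\sigma|\le t$, we define a complex $\cC_\sigma$ and a $|\sigma|$-vector $\Phi(\sigma)$ on it. With $\Phi$ extended linearly, they will satisfy the following.
\begin{enumerate}[label=(R\arabic*)]
\item $\Phi(\sigma)=\sigma$ whenever $\sigma\in\cC$.
\item $\partial_i\Phi(\sigma)=\Phi(\partial_i\sigma)$ for all $i\le|\sigma|$.
\item The faces of $\cC_\sigma$ have size at most $|\sigma|$, and $\|\Phi(\sigma)\|=O(1)$. Moreover, $V(\cC_\sigma)=\sigma\cup\bigcup_{\tau\In\sigma}R(\tau)$ for certain sets $R(\tau)$ of size at most $t^2$.
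\end{enumerate}
We proceed in order of increasing $k:=|\sigma|$. If $\sigma\in\cC$, let $\cB_\sigma=\cC_\sigma$ consist of all subsets of $\sigma$, and put $\Phi(\sigma):=\sigma$ and $R(\sigma):=\emptyset$. Otherwise $k\ge2$, and we put
\[
\cB_\sigma:=\bigcup_{\tau\subsetneq\sigma}\cC_\tau\quad\text{and}\quad v:=\Phi(\partial_{k-1}\sigma).
\]
By (R2) for smaller sets and~\eqref{eq:shadow}, we have $\partial_iv=(k-i)\Phi(\partial_i\sigma)$ for $i<k$. So $v$ is a $k$-divisible vector on $\cB_\sigma$. Let $\cC_\sigma$ and $\Phi(\sigma):=w$ be given by Lemma~\ref{lem:cone}, and let $R(\sigma)$ be the set of new vertices. Then $(k-i)\partial_iw=\partial_iv$ for $i<k$, which gives (R2). Properties (R1) and (R3) are clear.

By (R2), the map $\Phi$ preserves both null vectors and $r$-divisible vectors. By (R3), $\cC_\sigma$ has at most $t+t^22^t\le r$ vertices, so it is a compressible extension of $\cB_\sigma$. We stress that the construction only requires the vertices of $R(\sigma)$ to be distinct and to lie outside $V(\cB_\sigma)$. They may coincide with vertices used elsewhere.

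\subsection{Integral decompositions}

We first use the retraction with entirely new sets $R(\sigma)$.

\begin{lemma}\label{lem:integral}
Let $v$ be an $r$-divisible $t$-vector on a complex. Then this complex has a compressible extension on which there is an $r$-vector $w$ with $\partial_tw=v$.
\end{lemma}

\begin{proof}
Run the filling procedure with $j=t$ and $k=r$. At step $i$, let $\cC$ be the current complex. Construct $\Phi$ for $\cC$ using pairwise disjoint sets $R(\sigma)$ of new vertices, and add all the $\cC_\sigma$ to $\cC$. This is a compressible extension.

By Lemma~\ref{lem:oct}, $u_i$ is a signed sum of $i$-octahedra $O$ with vertices in $V(\cC)$. By (R1), $u_i=\Phi(u_i)$ is the sum of the corresponding null vectors $u=\pm\Phi(O)$. We use this splitting in the procedure. The terms of $O$ have $3^i$ subsets altogether, so by (R3) the terms of $u$ span at most $2t+t^23^t\le r$ vertices. Each vertex of $R_u$ therefore shares a face with at most $2r$ vertices at the time it is added. So every step is a compressible extension.
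\end{proof}

\section{Absorbers}\label{sec:abs}

\subsection{Absorbing one $t$-graph}

Fix a prime $p\ge r$. Let $\Omega$ be the complete $r$-partite $t$-graph with classes $\{j\}\times\mathbb F_p$ for $1\le j\le r$. We identify a transversal of the classes with a function from $\{1,\dots,r\}$ to $\mathbb F_p$. By interpolation, the polynomials of degree less than $t$ form an $r$-decomposition $\Upsilon$ of $\Omega$. Each of them agrees with $j\mapsto j^t$ in at most $t$ places. Translating $\Upsilon$, we obtain the following for every transversal $Q$.
\begin{enumerate}[label=($\Omega$\arabic*)]
\item $\Omega\sm\partial Q$ has an $r$-decomposition.
\item $\Omega$ has an $r$-decomposition in which each block meets $Q$ in at most $t$ vertices.
\end{enumerate}
When we add a copy of $\Omega$ to a complex, we add all its partial transversals as faces.

\begin{lemma}\label{lem:absorber}
Let $L$ be an $r$-divisible $t$-graph whose edges are faces of a complex. Then this complex has a compressible extension containing a $t$-graph $A$ of new faces such that both $A$ and $A\cup L$ have $r$-decompositions.
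\end{lemma}

\begin{proof}
By Lemma~\ref{lem:integral} we may assume that there are multisets $\cQ^+,\cQ^-$ of faces of size $r$ with
\begin{equation}\label{eq:signed}
L=\sum_{Q\in\cQ^+}\partial Q-\sum_{Q\in\cQ^-}\partial Q.
\end{equation}
Repeated members are treated as different.

\medskip\noindent\emph{Step 1: Boosters.}
For each $Q\in\cQ^+\cup\cQ^-$ add a copy $\Omega_Q$ of $\Omega$ which has $Q$ as a transversal and whose other vertices are new. The \emph{booster} of $Q$ is $\Omega_Q\sm\partial Q$. Fix a decomposition of $\Omega_Q$ as in ($\Omega$2). For $T\in\partial Q$ let $S(Q,T)$ be its block containing $T$. Then $S(Q,T)\cap Q=T$.

\medskip\noindent\emph{Step 2: Hinges.}
For each $t$-set $T$, match the members of $\cQ^-$ containing $T$ to distinct members of $\cQ^+$ containing $T$. By~\eqref{eq:signed} this is possible, and it leaves one member of $\cQ^+$ unmatched if $T\in L$ and none otherwise.

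Consider a pair $Q^+,Q^-$ matched at $T$, and put $s:=r-t$. Let $S_0:=S(Q^+,T)$ and $S_{2s}:=S(Q^-,T)$. For $0<a<2s$ let $S_a$ consist of $T$ and $s$ new vertices. Colour each $S_a\sm T$ bijectively with $1,\dots,s$, and $T$ with $s+1,\dots,r$. For $0\le a<2s$ add a copy $\Omega_a$ of $\Omega$ whose classes are indexed by the colours, which has $S_a$ and $S_{a+1}$ as transversals, and whose other vertices are new. The \emph{hinge} of the pair is
\[
H:=\Big(\bigcup_{a}\Omega_a\Big)\sm(\partial S_0\cup\partial S_{2s}).
\]
We have disjoint unions
\[
H\cup(\partial S_0\sm\{T\})=\bigcup_a(\Omega_a\sm\partial S_{a+1}),\qquad
H\cup(\partial S_{2s}\sm\{T\})=\bigcup_a(\Omega_a\sm\partial S_a),
\]
so both of these $t$-graphs have $r$-decompositions by ($\Omega$1).

\medskip\noindent\emph{Step 3: The two decompositions.}
Let $A$ be the union of all boosters and hinges. Each edge of a booster or hinge contains a vertex which was introduced for that booster or hinge. So they are pairwise edge-disjoint and consist of new faces.

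To decompose $A\cup L$, use ($\Omega$1) on the boosters of $\cQ^-$. For each $Q\in\cQ^+$ take the blocks of the fixed decomposition of $\Omega_Q$, except for those $S(Q,T)$ for which $Q$ is matched at $T$. These blocks cover each edge of $L$ once. What remains is the union of the $t$-graphs $H\cup(\partial S_0\sm\{T\})$, which we have just decomposed. To decompose $A$, exchange the roles of $\cQ^+$ and $\cQ^-$ and use $S_{2s}$ in place of $S_0$. This time every block $S(Q,T)$ is left out.

\medskip\noindent\emph{Step 4: Compression.}
We compress all boosters and hinges together. For each $Q$, the graph $P$ receives a new $r$-clique which is completely joined to $Q$. The new vertices in the $j$th class of $\Omega_Q$ are mapped to its $j$th vertex. The vertices of this clique have fewer than $2r$ earlier neighbours.

Now consider a hinge. Let $x_1,\dots,x_s$ and $y_1,\dots,y_s$ be the images of $S_0\sm T$ and $S_{2s}\sm T$, indexed by colour. Add a clique $z_1,\dots,z_s$ to $P$, and join $z_j$ to $T$, to all $x_i$ with $i>j$ and to all $y_i$ with $i<j$. Each $z_j$ has at most $2(s-1)+t\le2r$ earlier neighbours. For $0\le a\le s$ put
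\[
P_a:=(z_1,\dots,z_a,x_{a+1},\dots,x_s),\qquad P_{s+a}:=(y_1,\dots,y_a,z_{a+1},\dots,z_s).
\]
Each of these is a clique joined completely to $T$, and consecutive ones differ in just one position. Map $S_a\sm T$ to $P_a$ according to colour.

For each $0\le a<2s$, add a further $t$-clique $T_a$ to $P$, joined completely to $T\cup P_a\cup P_{a+1}$. Its vertices have at most $r+t\le2r$ earlier neighbours. Map the remaining vertices of $\Omega_a$ to $P_a$ and $T_a$ according to colour, using $T_a$ for the colours above $s$. Two vertices of $\Omega_a$ with distinct colours at most $s$ are mapped to distinct vertices of $P_a$ or to distinct vertices of $P_{a+1}$. All other new faces of size $2$ in $\Omega_a$ are clearly mapped to edges too. So (C1) and (C2) hold.
\end{proof}

\subsection{Absorbing all leftovers}

We now use the retraction a second time, for the complex of all cliques of $G$.

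\begin{lemma}\label{lem:omni}
Let $0<\gamma<1/t$, let $n$ be large and suppose that $D\le3n/(8r)$. Let $X\In\cK_t(G)$ satisfy $\Delta(X)\le2n^{1-\gamma}$. Then there is $A\In\cK_t(G)\sm X$ with $\Delta(A)=O(n^{1-\gamma}\log^2n)$ such that $A\cup L$ has an $r$-decomposition for every $r$-divisible $L\In X$.
\end{lemma}

\begin{proof}
Let $A_0$ and $\cF$ be given by Theorem~\ref{thm:omni}, so $\Delta(A_0)=O(n^{1-\gamma})$. The edges of $A_0$ need not be cliques of $G$.

\medskip\noindent\emph{Step 1: The retraction on sets of size less than $t$.}
Let $\cC$ be the complex of all cliques of $G$. We perform the construction of Section~\ref{sub:ret} for $k=1,\dots,t-1$, embedding each $\cC_\sigma$ in $G$ before moving to the next value of $k$. We maintain that the family of $\cC_\sigma$ with $|\sigma|=k$ is $(O(n^k\log^2n),k)$-spread. This is clear for $k=1$.

Suppose that it holds for $k-1$, and let $|\sigma|=k$. Each face of $\cB_\sigma$, other than possibly $\sigma$ itself, has size at most $k-1$ and belongs to $\cC_\tau$ for some $(k-1)$-set $\tau\subset\sigma$. Each $\tau$ lies in at most $n$ sets $\sigma$. So the $\cB_\sigma$ form an $(O(n^k\log^2n),k)$-spread family, and Lemma~\ref{lem:embed}(i) embeds their extensions $\cC_\sigma$ as required.

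\medskip\noindent\emph{Step 2: Fake edges.}
Each $(t-1)$-set lies in $O(n^{1-\gamma})$ edges of $X\cup A_0$. Hence the $\cB_\sigma$ with $\sigma\in X\cup A_0$ form an $(M,t-1)$-spread family, for some $M$ of order $n^{t-\gamma}\log^2n$.

For $\sigma\in X$ let $F(\sigma):=\{\sigma\}$. For $\sigma\in A_0$, construct $\cC_\sigma$ and $\Phi(\sigma)$, and write $\Phi(\sigma)$ as a sum of $O(1)$ summands $\pm T$. For each summand, extend $T$ by new vertices to a face $S$ of size $r$. If the summand is $-T$, put $\partial S\sm\{T\}$ into $F(\sigma)$. If it is $+T$, extend each $T'\in\partial S\sm\{T\}$ by further new vertices to a face $S'$ of size $r$, and put all the $\partial S'\sm\{T'\}$ into $F(\sigma)$. In all cases,
\begin{equation}\label{eq:fake}
F(\sigma)-\Phi(\sigma)\text{ is $r$-divisible},
\end{equation}
since it is an integer combination of vectors $\partial S$ and $\partial S'$.

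For $\sigma\in A_0$, the $t$-graph $F(\sigma)$ consists of new faces of a compressible extension of $\cB_\sigma$ with $O(1)$ vertices. By Lemma~\ref{lem:embed}(ii) we can embed these extensions so that the $F(\sigma)$ with $\sigma\in X\cup A_0$ are pairwise disjoint subsets of $\cK_t(G)$, and the complexes they generate form an $(O(M),t-1)$-spread family.

\medskip\noindent\emph{Step 3: One absorber for each member of $\cF$.}
For $Q\in\cF$ let $F(Q):=\bigcup_{\sigma\in\partial Q}F(\sigma)$. The vector $\Phi(\partial Q)$ is $r$-divisible by (R2), so $F(Q)$ is $r$-divisible by~\eqref{eq:fake}. Apply Lemma~\ref{lem:absorber} to $F(Q)$ and the complex it generates, and call the resulting $t$-graph $A_Q$. Only boundedly many isomorphism types of $F(Q)$ occur, so the extensions may be taken to have $O(1)$ vertices.

Each $\sigma$ lies in $O(1)$ members of $\cF$. So the complexes generated by the $F(Q)$ are again $(O(M),t-1)$-spread. By Lemma~\ref{lem:embed}(ii), with $Y:=\bigcup_{\sigma\in X\cup A_0}F(\sigma)$, we can embed the $A_Q$ in $\cK_t(G)\sm Y$ disjointly and with $(O(M),t-1)$-spread images. Put
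\[
A:=\bigcup_{\sigma\in A_0}F(\sigma)\cup\bigcup_{Q\in\cF}A_Q.
\]
Then $\Delta(A)=O(Mn^{1-t})=O(n^{1-\gamma}\log^2n)$.

Let $L\In X$ be $r$-divisible, and let $\cF_L\In\cF$ be an $r$-decomposition of $L\cup A_0$. Then $A\cup L$ is the disjoint union of the $A_Q\cup F(Q)$ with $Q\in\cF_L$ and the $A_Q$ with $Q\in\cF\sm\cF_L$. Each of these has an $r$-decomposition.
\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We may assume that $\eps<1/\eul$. Let $\eta$ be given by Corollary~\ref{cor:frac} for $C=1$ and $\eps$. Let $n$ be large, and let $G$ be $(r,t)$-divisible with $D\le(1/\eul-\eps)n/r$. Then $D\le3n/(8r)$, and $z(G)\ge(1+\eps)r/n$ by Lemma~\ref{lem:Z}. Put $k:=\binom rt$ and $\beta:=1/(4(r-t))$. Let $\alpha$ be given by Theorem~\ref{thm:nibble}, and put $\gamma:=\min\{\alpha,1\}/(4k)$.

Form $X$ by keeping each $t$-clique independently with probability $n^{-\gamma}$. With high probability $\Delta(X)\le2n^{1-\gamma}$. For $T\in\cK_t(G)$, let $N_T$ count the $r$-cliques $Q\supseteq T$ with $\partial Q\sm\{T\}\In X$. Since $T$ lies in $\Omega(n^{r-t})$ cliques of size $r$, we have $\ex N_T=\Omega(n^{r-t-\gamma k})$. There are $O(n^{t-j})$ sets of size $t$ meeting $T$ in $j<t$ vertices, and each of them affects $N_T$ by at most $n^{r-2t+j}$. The squares of these effects sum to $O(n^{2(r-t)-1})$. As $2\gamma k\le1/2$, the bounded differences inequality allows us to fix $X$ with $\Delta(X)\le2n^{1-\gamma}$ and $N_T=\Omega(n^{r-t-\gamma k})$ for all $T$.

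Let $A$ be given by Lemma~\ref{lem:omni}, and put $E:=\cK_t(G)\sm(X\cup A)$. By Corollary~\ref{cor:frac}, $E$ has a fractional $r$-decomposition $\omega$ with weights at most $1/d_0$, where $d_0:=cn^{r-t}$. Form a $k$-graph $\cH_1$ on $E$ by including each $\partial Q$ independently with probability $d_0\,\omega(Q)$. By Chernoff's inequality we may assume that all its degrees are $(1\pm n^{-1/3})d_0$. Let $\cH_2$ consist of those $\partial Q$ with one element in $E$ and all others in $X$.

We check the conditions of Theorem~\ref{thm:nibble} with $d:=(1+n^{-1/3})d_0$. Since $d^{-\beta}$ has order $n^{-1/4}$, the degrees in $\cH_1$ are as required. Two $t$-sets lie in at most $n^{r-t-1}\le d^{1-\beta}$ common $r$-sets. In $\cH_2$, each $T\in E$ has degree $N_T\ge d^{1-\alpha}$. Each element of $X$ has degree $O(\Delta(X)n^{r-t-1})\le d$, because every edge of $\cH_2$ through it contains another element of $X$.

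We obtain $r$-cliques which cover no $t$-clique twice and leave exactly $A\cup L$ uncovered, for some $L\In X$. As $\cK_t(G)$ is $r$-divisible, so is $A\cup L$. Lemma~\ref{lem:omni}, applied to the empty leftover, shows that $A$ is $r$-divisible. Hence $L$ is $r$-divisible, and so $A\cup L$ has an $r$-decomposition. This completes the design.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{A necessary condition}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(ii)]
Choose an even $k=t_0\ge2$ with $\sum_{j>k}C^j/j!\le\eps^{2C}/3$, and put $\zeta:=\eps^{2C}\eul^{-C}/3$. Let $\eta$ be small in terms of $C$, $k$ and $\zeta$.

Choose an $r$-clique $K$ with probability proportional to its weight in the fractional design. Then choose a uniformly random sequence $v_1,\dots,v_t$ of distinct vertices of $K$. This is a uniformly random ordered $t$-clique of $G$. We claim that each clique $J=\{x_1,\dots,x_j\}$ with $j\le k$ satisfies
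\begin{equation}\label{eq:marg}
\pr(J\In K)=(1\pm\zeta)(r/n)^j.
\end{equation}
Let $i\le j$ and condition on $v_h=x_h$ for all $h<i$. Given all the other entries, each $v_h$ with $h\ge i$ is uniform on a set of between $n-tD$ and $n$ vertices. So the probability that some $v_h$ with $h>i$ is a non-neighbour of $x_i$ is at most $tD/(n-tD)$. If this does not happen, then $x_i$ is one of the possible values of $v_i$. Hence the conditional probability that $v_i=x_i$ lies between
\[
\frac1n\Big(1-\frac{tD}{n-tD}\Big)\quad\text{and}\quad\frac1{n-tD}.
\]
The product of these $j$ probabilities is $\pr(J\In K)/(r(r-1)\cdots(r-j+1))$. As $tD\le C\eta n$ and $r\ge1/\eta$, we obtain~\eqref{eq:marg}.

Let $|A|\le Cn/r$ and $N:=|K\cap A|$. Put $m_j:=|\cK_j(G[A])|(r/n)^j\le C^j/j!$. By~\eqref{eq:marg}, $\ex\binom Nj=(1\pm\zeta)m_j$ for $j\le k$; in particular $\ex N\le2C$. Let $0\le\theta\le1-\eps$. Since $k$ is even, Taylor's theorem gives
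\begin{equation}\label{eq:bonf}
\sum_{j=0}^k(-\theta)^j\binom Nj\ge(1-\theta)^N.
\end{equation}
By Jensen's inequality, the right-hand side has expectation at least $\eps^{2C}$. Therefore
\[
Z_A(\theta r/n)=\sum_{j\ge0}(-\theta)^jm_j\ge\eps^{2C}-\zeta\eul^C-\sum_{j>k}\frac{C^j}{j!}>0.\qedhere
\]
\end{proof}

\subsection{The extremal graphs}

For $0<q<1$ let
\[
f_q(u):=\sum_{j\ge0}q^{\binom j2}\frac{(-u)^j}{j!},\qquad\text{so that}\qquad f_q(0)=1\quad\text{and}\quad f_q'(u)=-f_q(qu).
\]
The proof of the next lemma is the classical oscillation argument for delay equations~\cite{KC}.

\begin{lemma}\label{lem:delay}
For every $c>1/\eul$ there are $0<q<1$ and $u>0$ with $(1-q)u\le c$ and $f_q(u)<0$.
\end{lemma}

\begin{proof}
Fix $c'$ with $1/\eul<c'<c$. Let $m$ be large, and put $q:=1-c/m$ and $f:=f_q$. It suffices to show that $f$ takes a negative value on $[0,m]$, so suppose that it does not. Then $f$ is non-increasing on $[0,m]$. It is positive on $[0,m)$, since its derivative would be negative at a first zero.

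On $[0,m)$ let $\rho(u):=-f'(u)/f(u)=f(qu)/f(u)\ge1$. Then
\[
\rho(u)=\exp\Big(\int_{qu}^u\rho(s)\,ds\Big)\ge\eul\int_{qu}^u\rho(s)\,ds.
\]
For $u_0:=c'm/c\le u\le m$ we have $c'\le u-qu\le c$. By induction on $j$, it follows that $\rho\ge(\eul c')^j$ on $[u_0+jc,m)$. Hence $\rho$ is as large as we like on $[m-c',m)$ if $m$ is large.

On the other hand, with $a:=c'/2$,
\[
f(m-a)\ge f(m-a)-f(m)=\int_{m-a}^mf(qs)\,ds\ge af(m-c)\ge af(m-2a).
\]
So $\int_{m-2a}^{m-a}\rho(s)\,ds\le\log(1/a)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $c>1/\eul$ and $0<\xi<1$ with $c/(1-\xi)^3<1/\eul+\eps$. Let $q$ and $u$ be given by Lemma~\ref{lem:delay}. Put $C:=1+u/(1-\xi)^2$. Let $t_0$ and $\eta$ be given by Theorem~\ref{thm:criterion} for $C$ and $\xi$, where we may assume that $\eta<1/C$. Let $t_0\le t\le\eta r$.

For a graph $J$ on $m$ vertices, let $J[a]$ be obtained by replacing each vertex by a clique of size $a$ and each edge by a complete bipartite graph. Then
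\[
Z_{V(J[a])}\Big(\frac u{am}\Big)=\sum_{j\ge0}p_j\frac{(-u)^j}{j!},
\]
where $p_j$ is the probability that $j$ independent uniform vertices of $J[a]$ are distinct and form a clique. This differs by at most $j^2/m$ from its value for $a=1$. If $J$ is the binomial random graph with edge probability $q$, then the latter tends to $q^{\binom j2}$ in probability as $m\to\infty$. Since $f_q(u)<0$, we can thus fix $m$ and $J$ such that
\begin{equation}\label{eq:J}
z(J[a])<\frac u{am}\ \text{ for all }a\ge1,\qquad\text{and}\qquad m-\delta(J)\le\frac{(1-q)m}{1-\xi}.
\end{equation}

Let $a$ be a large multiple of $t!\,r!$. Choose $n\equiv t-1\pmod{t!\,r!}$ with
\[
(1-\xi)^2\frac{ram}u\le n\le(1-\xi)\frac{ram}u.
\]
Then $am<Cn/r<n$. Let $G$ be the join of $J[a]$ and a clique on $n-am$ vertices. We have $D\le am\le Cn/r$, and by~\eqref{eq:J} also $z(J[a])<(1-\xi)r/n$. So by Theorem~\ref{thm:criterion}(ii), $G$ does not even have a fractional $(r,t)$-design. Moreover,
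\[
D\le\frac{(1-q)am}{1-\xi}\le\frac{cn}{(1-\xi)^3r}<\Big(\frac1\eul+\eps\Big)\frac nr.
\]

It remains to check that $G$ is $(r,t)$-divisible. Let $V_0$ be the added clique, and let $V_1,\dots,V_m$ be the cliques of size $a$. Let $I$ be an $i$-clique with $i<t$, and put $i_h:=|I\cap V_h|$. The number of $t$-cliques containing $I$ is the sum of
\[
\prod_{h=0}^m\binom{|V_h|-i_h}{j_h}
\]
over those $(j_0,\dots,j_m)$ with sum $t-i$ for which the classes $V_h$ with $i_h+j_h>0$ are pairwise joined. Regard the binomial coefficients as polynomials in their upper arguments. Modulo $r!$, we may then replace $|V_0|$ by $t-1$ and each other $|V_h|$ by $0$. A product now vanishes if $j_h>0$ for some $h\ge1$ with $i_h=0$. All other sequences $(j_h)$ with sum $t-i$ occur in the sum. By Vandermonde's identity the total is $\binom{t-1-i}{t-i}=0$. So the number of $t$-cliques containing $I$ is divisible by $r!$, and hence by $\binom{r-i}{t-i}$.
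\end{proof}

\section{Concluding remarks}

We have determined the constant in the threshold only in the limit of large strength. For any fixed $t\ge2$, and in particular for $K_r$-decompositions, our results do not determine it. The construction of~\cite{DHLP} can be viewed as the first case of the obstruction in Section~\ref{sec:lower}. Indeed, let $|A|=un/r$, and let each vertex of $A$ have $cn/r$ non-neighbours in $A$. For large $r$, inequality~\eqref{eq:bonf} with $k=2$ and $\theta=1$ then gives $1-u+u(u-c)/2\ge0$, which fails at $u=\sqrt2$ as soon as $c>2\sqrt2-2$. Theorem~\ref{thm:main} shows that these inclusion--exclusion obstructions give the correct threshold as $t\to\infty$. It is natural to ask whether they do so for each fixed strength. For $t=2$ this would mean that the construction of~\cite{DHLP} is asymptotically optimal.

Finally, the fractional results and the lower bound need only $t\le\eta r$. The condition $r\ge2t^23^t$ enters solely through the number of vertices used by the retraction, and we expect that it can be removed from Theorem~\ref{thm:main}(i).

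\end{document}
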